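\documentclass[a4paper,12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{examples}{Examples}

\begin{document}
\title[The fractional Landis conjecture]{The Landis conjecture for the fractional Laplacian and the Beurling--Domar condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast a solution of $(-\Delta)^su+Vu=0$ on $\R^n$ can decay, for every non-integer $s>0$. Given a non-decreasing function $\omega$, a non-zero solution with $e^{\omega(|x|)}u\in L^1$ exists for some bounded $V$, real or complex, if and only if $\int_1^\infty\omega(t)t^{-2}\,dt<\infty$. For $0<s<1$ we also show that Kato's theorem on the absence of positive eigenvalues fails even for $V\in C_c^\infty$, and that $V=O(1/|x|)$ is the sharp condition excluding rapidly decreasing eigenfunctions of positive energy.
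\end{abstract}
\maketitle

\section{Introduction}

Landis conjectured that a non-zero solution of $-\Delta u+Vu=0$ on $\R^n$ with bounded $V$ cannot decay like $\exp(-|x|^{1+\eps})$. Meshkov \cite{M92} showed that for complex $V$ the critical exponent is $4/3$ rather than $1$; for real $V$ in the plane the conjecture was proved in \cite{LMNN}. R\"uland and Wang \cite{RW19} took up the same question for
\begin{equation}\label{eq}
(-\Delta)^su+Vu=0,\qquad 0<s<1.
\end{equation}
Here $(-\Delta)^s=|D|^{2s}$, $D=-i\nabla$, and Fourier multipliers are defined by
\[
\widehat{m(D)u}=m\,\widehat u,\qquad \widehat u(\xi)=\int_{\R^n}e^{-ix\cdot\xi}u(x)\,dx .
\]
They proved that $\int e^{|x|^b}|u|^2\,dx<\infty$ forces $u=0$ in two cases: if $b>1$ and both $V$ and $x\cdot\nabla V$ are bounded, and if $s>1/4$, $b>4s/(4s-1)$ and $V$ is bounded. Kow \cite{K22} treated variable coefficients, and Kow and Wang \cite{KW23} reached exponential decay for $s=1/2$. These results leave open the conjecture for general $s$ and bounded $V$, as well as the optimal rate of decay.

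We settle both questions. For every $n\ge1$, every non-integer $s>0$ and every non-decreasing $\omega\ge0$, the implication
\[
V\in L^\infty,\quad e^{\omega(|x|)}u\in L^1,\quad (-\Delta)^su+Vu=0\quad\Longrightarrow\quad u=0
\]
is valid exactly when $\omega$ violates the Beurling--Domar condition
\begin{equation}\label{BD}
\int_1^\infty\frac{\omega(t)}{t^2}\,dt<\infty,
\end{equation}
see Corollary \ref{Landis}. Thus the true threshold is sub-exponential and does not depend on $s$ or $n$. It is also the same for real and complex potentials.

The solutions that we construct are eigenfunctions of positive energy for potentials tending to zero. This leads to a second question. By Kato's theorem \cite{K59}, $-\Delta+V$ has no positive eigenvalues if $V=o(1/|x|)$. For fractional and relativistic operators, analogues of the von Neumann--Wigner potential \cite{NW29} were found in \cite{LS17,C20}, and absence of positive eigenvalues is known under additional hypotheses, for instance of virial type, see \cite{ILS22}. To our knowledge, it has been open whether fast decay of $V$ alone is enough. Theorem \ref{embedded} shows that it is not: every positive number is an eigenvalue of $(-\Delta)^s+V$, $0<s<1$, for some real $V\in C_c^\infty$. What remains true is that no eigenfunction of positive energy decays faster than every power if $V=O(1/|x|)$, and this condition is optimal, see Theorem \ref{Kato}.

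The starting point is the Liouville theorem of Berger, Schilling, Shargorodsky and Sharia \cite{BSSS24} for sub-exponentially \emph{growing} solutions of $m(D)f=0$. Their idea is that the Beurling--Domar condition allows one to localize in frequency without leaving the weighted space. One can then divide by a symbol wherever it does not vanish, and work with entire functions which satisfy weighted estimates. We apply this idea to \emph{decaying} solutions. The weight is replaced by a positive band-limited function, and a local division of symbols makes $(-\Delta)^su$ vanish on the nodal set of $u$. That is what produces a bounded real potential.

Several other ingredients are classical. The infinite product in Section \ref{S2} is a zero-free variant of Ingham's \cite{I34}. That a non-smooth symbol obstructs fast decay is familiar from dispersive equations \cite{I86}, and Lemma \ref{oneD} is in the spirit of anti-locality arguments \cite{SG65}. Lemma \ref{sector} uses the Mellin transform and half-integer exponents in the manner of Jerison and Kenig \cite{JK85}.

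Section \ref{S2} is devoted to band-limited weights. In Section \ref{S3} we collect the estimates for Fourier multipliers, and Section \ref{S4} contains the theorems and their proofs. Section \ref{S5} compares the results with the local case and records what is not covered.

\section{Band-limited weights and the Beurling--Domar condition}\label{S2}

The \emph{spectrum} of a function is the support of its Fourier transform. We write $\mathcal S$ for the Schwartz class and $\|f\|_{L^1_g}:=\|gf\|_{L^1}$.

\begin{lemma}\label{h}
There are $B\ge1$ and $h\in C^\infty(\R^n)$ with spectrum in $\{|\xi|\le1\}$ such that $0<h\le h(0)=1$ and
\begin{equation}\label{hest}
h(x)\le\frac{B}{1+|x|},\qquad |\partial^\gamma h(x)|\le \frac{B^{|\gamma|}}{1+|x|}\,h(x)\quad\text{for }|\gamma|\ge1 .
\end{equation}
\end{lemma}
\begin{proof}
The weight $g(x)=(1+|x|)^2$ is submultiplicative, so $L^1_g$ is a convolution algebra. Choose $\chi\in\mathcal S$ with $\widehat\chi=1$ on the unit ball. If $f\in\mathcal S$ has spectrum in that ball, then $f=f*\chi$, and hence $\|\partial_jf\|_{L^1_g}\le\|\partial_j\chi\|_{L^1_g}\|f\|_{L^1_g}$. Fix such a function $\varphi\ge0$, $\varphi\not\equiv0$. By iteration, $\|\partial^\gamma\varphi\|_{L^1_g}\le C^{|\gamma|+1}$.

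The function $w(x)=(1+|x|)^{-1}$ satisfies $|\nabla w|\le w^2$ a.e. and
\[
(1+|y|)^{-1}w(x)\le w(x-y)\le(1+|y|)\,w(x).
\]
So $H:=\varphi*w$ is bounded above and below by positive multiples of $w$, and
\[
|\partial^\gamma\partial_jH|=|\partial^\gamma\varphi*\partial_jw|\le C^{|\gamma|+1}w^2 .
\]
Take $h(x):=H(x+x_0)/H(x_0)$, where $x_0$ is a maximum point of $H$.
\end{proof}

For an infinite summable sequence of numbers $\eps_j>0$, put
\begin{equation}\label{a}
\sigma:=\sum_j\eps_j,\qquad a(x):=\prod_jh(\eps_jx),\qquad \rho(x):=\sum_j\frac{\eps_j}{1+\eps_j|x|}.
\end{equation}
Then $\rho\le\sigma$, and $\rho(x)\to0$ as $|x|\to\infty$ by dominated convergence.

\begin{lemma}\label{product}
The function $a$ is strictly positive, belongs to $\mathcal S$, has spectrum in $\{|\xi|\le\sigma\}$, and
\begin{equation}\label{aest}
|\partial^\gamma a|\le B^{|\gamma|}\sigma^{|\gamma|-1}\rho\,a\quad\text{for }|\gamma|\ge1 .
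\end{equation}
Moreover, if $\omega:[0,\infty)\to[0,\infty)$ is non-decreasing and satisfies \eqref{BD}, then the $\eps_j$ can be chosen so that $\sigma$ is as small as we please and
\begin{equation}\label{adecay}
a(x)\le Ce^{-\omega(|x|)-\sqrt{|x|}} .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{hest}, $e^{-\sqrt nB|y|}\le h(y)\le1$. So the partial products decrease to a positive limit. Their spectra lie in $\{|\xi|\le\sigma\}$.

Apply $k=|\gamma|$ first-order derivatives to a partial product. The result is a sum over all choices $(j_1,\dots,j_k)$ of the factors that receive these derivatives. By \eqref{hest}, the corresponding term is bounded by the partial product times
\[
B^k\eps_{j_1}\cdots\eps_{j_k}(1+\eps_{j_1}|x|)^{-1}.
\]
Summation gives \eqref{aest} for the partial products. Hence they converge in $C^\infty_{\rm loc}$ and in $\mathcal S'$, which proves \eqref{aest} and the claim about the spectrum. Since $a\le\prod_{j\le N}B(1+\eps_j|x|)^{-1}$ for every $N$, we have $a\in\mathcal S$.

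Now let $\Omega(t):=\omega(t)+\sqrt t$ and $t_j:=\inf\{t:\Omega(t)\ge j\}$ for integers $j>\Omega(1)$. Then $t_j\ge1$, and $t_j<t$ implies $j\le\Omega(t)$. Therefore
\[
\sum_j\frac1{t_j}=\int_1^\infty\frac{\#\{j:t_j<t\}}{t^2}\,dt\le\int_1^\infty\frac{\Omega(t)}{t^2}\,dt<\infty .
\]
Use the sequence $\eps_j:=eB/t_j$, $j\ge J$. Its sum is small if $J$ is large. For $J\le j\le\Omega(|x|)$ we have $\eps_j|x|\ge eB$, so $h(\eps_jx)\le1/e$. Thus $a(x)\le e^{J-\Omega(|x|)}$.
\end{proof}

\begin{examples}
1) Let $0<b<1$ and $\eps_j=cj^{-1/b}$. Counting the indices with $\eps_j|x|\ge eB$ gives $a(x)\le Ce^{-c'|x|^b}$ with some $c'>0$. Also, $\rho(x)\le\sum_j\min\{\eps_j,1/|x|\}=O(|x|^{b-1})$.

2) Let $\kappa$ be any positive function with $\kappa(r)\to\infty$ as $r\to\infty$. Choose the $\eps_j$ so that $\eps_{j+1}\le\eps_j/2$ and $\kappa(r)\ge j^2$ for all $r\ge1/\eps_j$. Then
\begin{equation}\label{sparse}
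|x|\rho(x)\le\#\{j:\eps_j|x|\ge1\}+2\le\sqrt{\kappa(|x|)}+2 .
\end{equation}
Here, too, $\sigma$ can be made arbitrarily small.
\end{examples}

\section{Estimates for Fourier multipliers}\label{S3}

We begin with the action of multipliers on the weight $a$. Only the values of the symbol near the origin matter.

\begin{lemma}\label{mult}
Let $p$ be holomorphic near $0\in\C^n$, and $p(0)=0$. There are $\sigma_p>0$ and constants $C_\beta$, independent of the sequence $(\eps_j)$, such that for $\sigma\le\sigma_p$ and all multi-indices $\beta$,
\[
|\partial^\beta p(D)a|\le C_\beta\,\rho\,a .
\]
\end{lemma}
\begin{proof}
Write $p(\xi)=\sum_{|\gamma|\ge1}p_\gamma\xi^\gamma$. Choose $r\in(0,1]$ with $\sum|p_\gamma|(2r)^{|\gamma|}<\infty$, and let $\sigma_p:=r/B$. The series converges uniformly on the spectrum of $a$. Hence \eqref{aest} gives
\[
|\partial^\beta p(D)a|\le\sum_{|\gamma|\ge1}|p_\gamma|\,|\partial^{\beta+\gamma}a|\le B\sum_{|\gamma|\ge1}|p_\gamma|\,r^{|\gamma|-1}\,\rho\,a .\qedhere
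\]
\end{proof}

The next lemma is the source of uniqueness. It rests on the following fact about Hardy spaces \cite[Ch.~II, \S4]{G06}: if a non-zero $Z\in L^2(\R)$ has spectrum in $[0,\infty)$ or in $(-\infty,0]$, then $(1+t^2)^{-1}\log|Z(t)|$ is integrable.

\begin{lemma}\label{oneD}
Let $\alpha>0$, $\alpha\notin2\N$. Let $U,W\in C^\infty(\R)$ be integrable together with all their derivatives, and let $\widehat W(\tau)=|\tau|^\alpha\widehat U(\tau)$. Suppose that $T\ge0$ is a non-increasing function on $[R,\infty)$, $R\ge1$, with $\int_R^\infty t^{-2}\log T(t)\,dt=-\infty$, and that
\[
\int_t^\infty\big(|U^{(k)}|+|W^{(k)}|\big)\le C_kT(t)\quad\text{for all }t\ge R,\ k\ge0 .
\]
Then $U=0$.
\end{lemma}
\begin{proof}
The hypothesis for $k+1$ gives $|U^{(k)}(t)|+|W^{(k)}(t)|\le C_{k+1}T(t)$ for $t\ge R$. Let $k:=\lfloor\alpha\rfloor+1$ and $\mu:=k-\alpha\in(0,1]$. For $\delta>0$ put
\[
Y_\delta(t):=\frac{(-1)^k}{\Gamma(\mu)}\int_0^\infty r^{\mu-1}e^{-\delta r}\,U^{(k)}(t+r)\,dr .
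\]
This involves only values of $U$ to the right of $t$. Splitting the integral at $r=1$, we obtain $|Y_\delta(t)|\le CT(t)$ for $t\ge R$, uniformly in $\delta$. Further,
\[
\widehat{Y_\delta}(\tau)=(-i\tau)^k(\delta-i\tau)^{-\mu}\,\widehat U(\tau),
\]
and this is dominated by $|\tau|^\alpha|\widehat U(\tau)|\in L^2$. So $Y_\delta$ converges in $L^2$, as $\delta\to0$, to a function $Y$ with
\[
\widehat Y(\tau)=e^{-i\pi\alpha\operatorname{sgn}(\tau)/2}\,\widehat W(\tau),\qquad |Y|\le CT\ \text{ a.e. on }[R,\infty).
\]
The Fourier transform of $Z_\pm:=Y-e^{\mp i\pi\alpha/2}W$ vanishes for $\pm\tau>0$, and $|Z_\pm|\le CT$ a.e. on $[R,\infty)$. By the fact quoted above, $Z_+=Z_-=0$. Subtracting gives $\sin(\pi\alpha/2)\,W=0$. Hence $W=0$, and so $U=0$.
\end{proof}

The last two lemmas are needed only for Theorem \ref{Kato}. Set
\[
\|f\|_N:=\big\||x|^Nf\big\|_{L^2},\qquad \mathcal S_0:=\{f\in\mathcal S:\partial^\gamma\widehat f(0)=0\text{ for all }\gamma\}.
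\]
We call $N$ \emph{admissible} if $N-n/2\in\{\frac12,\frac32,\frac52,\dots\}$.

\begin{lemma}\label{sector}
Let $P$ be a function on $(0,\infty)$. Suppose that $q(y):=P(e^y)$ extends to a bounded holomorphic function on a neighbourhood of a strip $|\Im y|\le d$ with $d>\pi/2$. Then $P(|D|)$ maps $\mathcal S_0$ into itself, and
\[
\|P(|D|)f\|_N\le C\|f\|_N\quad\text{for all }f\in\mathcal S_0\text{ and all admissible }N,
\]
where $C$ does not depend on $N$.
\end{lemma}
\begin{proof}
Cauchy's estimates give $|P^{(k)}(r)|\le C_kr^{-k}$, which proves the first claim.

Let $Y$ run through a real orthonormal basis of spherical harmonics, and let $l$ be the degree of $Y$. (If $n=1$, there are two of them, with $l=0,1$.) For $-n<\Re z<0$, one has \cite[Ch.~IV, Thm.~4.1]{SW71}
\[
\int f(x)|x|^zY\Big(\frac x{|x|}\Big)dx=\frac{i^l\,2^z}{\pi^{n/2}}\,\frac{\Gamma(\frac{l+n+z}2)}{\Gamma(\frac{l-z}2)}\int\widehat f(\xi)|\xi|^{-z-n}Y\Big(\frac\xi{|\xi|}\Big)d\xi .
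\]
For $f\in\mathcal S_0$ both sides are holomorphic in $\Re z>-n$, so the identity holds there. Take $z=c+i\tau$, where $c:=N-n/2$. The last integral is then the one-dimensional Fourier transform $\widehat{G_Y}(\tau)$ of
\[
G_Y(y):=e^{-cy}\int_{\mathbb S^{n-1}}\widehat f(e^y\theta)Y(\theta)\,d\theta .
\]
Plancherel's theorem in the variable $\log|x|$ yields
\begin{equation}\label{Mellin}
\|f\|_N^2=\frac{4^c}{2\pi^{n+1}}\sum_Y\int_\R w_l(\tau)^2\,|\widehat{G_Y}(\tau)|^2\,d\tau,\qquad
w_l(\tau):=\left|\frac{\Gamma(b_1+i\tau/2)}{\Gamma(b_2+i\tau/2)}\right| .
\end{equation}
Here $b_1=(l+n+c)/2$ and $b_2=(l-c)/2$ both belong to $\frac14+\frac12\Z$. For such $b$,
\[
-\frac d{dt}\log|\Gamma(b+it)|=\sum_{k\ge0}\frac t{(b+k)^2+t^2},\qquad \sum_{k\in\Z}\frac t{(b+k)^2+t^2}=\pi\tanh(2\pi t).
\]
So the first sum has the sign of $t$ and modulus at most $\pi$. Consequently,
\begin{equation}\label{Lip}
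|(\log w_l)'|\le\pi/2\quad\text{for all $l$ and all admissible $N$.}
\end{equation}

Applying $P(|D|)$ to $f$ multiplies each $G_Y$ by $q$. Let $\mathcal P$ be the bounded operator $\widehat G\mapsto\widehat{qG}$ on $L^2(\R)$, and let $M$ be the supremum of $|q|$ on the strip. If $F\in L^2(\R)$ has compact support, shifting the contour to $\Im y=\pm d$ gives
\[
\|e^{\pm d\tau}\mathcal PF\|_{L^2}\le M\|e^{\pm d\tau}F\|_{L^2}.
\]
Hence $\|1_{I_k}\mathcal P1_{I_j}\|\le Me^{d}e^{-d|k-j|}$ for $I_j:=[j,j+1)$. Together with \eqref{Lip}, this implies
\[
\|w_l\mathcal PF\|_{L^2(I_k)}\le Me^{d+\pi/2}\sum_{j\in\Z}e^{-(d-\pi/2)|k-j|}\,\|w_lF\|_{L^2(I_j)} .
\]
By Young's inequality, $\|w_l\mathcal PF\|_{L^2}\le C\|w_lF\|_{L^2}$ with $C$ depending only on $M$ and $d$. It remains to use \eqref{Mellin}.
\end{proof}

The following Carleman inequality is classical, cf.\ \cite[\S14.7]{H83}. We include its short proof.

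\begin{lemma}\label{Carl}
If $v\in\mathcal S$ and $N\ge1$, then $2\sqrt N\,\|v\|_N\le\|(\Delta+1)v\|_{N+1}$.
\end{lemma}
\begin{proof}
Let $\mu:=N+n/2-1>0$ and $w(t,\theta):=e^{\mu t}v(e^t\theta)$. This function and its derivatives decay exponentially as $t\to\pm\infty$. We have
\begin{gather*}
e^{(\mu+2)t}\big((\Delta+1)v\big)(e^t\theta)=Sw-2N\partial_tw,\\
S:=\partial_t^2+\Delta_{\mathbb S^{n-1}}+N^2-\tfrac14(n-2)^2+e^{2t}.
\end{gather*}
Taking norms in $L^2(dt\,d\theta)$ and integrating by parts,
\[
\|(\Delta+1)v\|_{N+1}^2\ge-4N\Re\langle Sw,\partial_tw\rangle=4N\|e^tw\|^2=4N\|v\|_N^2 .\qedhere
\]
\end{proof}

\section{Main results}\label{S4}

In the first two theorems, $m$ is real, even, continuous and positively homogeneous of degree $\alpha>0$. The model case is $m(\xi)=|\xi|^{2s}$. For $u\in L^1$, the expression $m(D)u$ is a well-defined tempered distribution.

\begin{theorem}\label{unique}
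Suppose that $\alpha\notin2\N$ and that the zero set of $m$ has empty interior. Let $u\in L^1(\R^n)$, and let $m(D)u$ coincide with an integrable function on $\{|x|>R\}$ for some $R\ge1$. If
\[
\int_R^\infty\frac{\log T(r)}{r^2}\,dr=-\infty,\quad\text{where}\quad T(r):=\int_{|x|>r}\big(|u|+|m(D)u|\big)\,dx,
\]
then $u=0$.
\end{theorem}
\begin{proof}
The distribution $f:=m(D)u$ is the sum of an integrable function and a distribution supported in $\{|x|\le R\}$. Let $\varphi\in C_c^\infty(\{|x|<1\})$. All derivatives of $\varphi*u$ and $\varphi*f$ are integrable, and their $L^1$ norms over $\{|x|>t\}$ are $O(T(t-1))$ for $t\ge R+1$.

Fix a unit vector $\theta$ with $m(\theta)\ne0$, and integrate over hyperplanes:
\[
U(t):=\int_{\theta^\perp}(\varphi*u)(t\theta+y)\,dy,\qquad W(t):=\frac1{m(\theta)}\int_{\theta^\perp}(\varphi*f)(t\theta+y)\,dy .
\]
Then $\widehat U(\tau)=\widehat\varphi(\tau\theta)\widehat u(\tau\theta)$ and $\widehat W(\tau)=|\tau|^\alpha\widehat U(\tau)$. Since $\{x\cdot\theta>t\}\subset\{|x|>t\}$, Lemma \ref{oneD} applies with $T(t-1)$ in place of $T(t)$. So $U=0$. As $\varphi$ is arbitrary, $\widehat u$ vanishes on the line $\R\theta$. These lines are dense in $\R^n$, and $\widehat u$ is continuous.
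\end{proof}

\begin{theorem}\label{exist}
Suppose that $m$ is real-analytic near a point $\xi_0\ne0$, and that $\lambda:=m(\xi_0)\neq0$. There are $\sigma_0>0$ and constants $C_\beta$ with the following property. For every sequence $(\eps_j)$ with $\sigma\le\sigma_0$, see \eqref{a}, there exist real-valued, real-analytic functions $V$ and $u\in\mathcal S\setminus\{0\}$ such that
\[
m(D)u+Vu=\lambda u,\qquad |u|\le2a,\qquad |\partial^\beta V|\le C_\beta\,\rho\quad\text{for all }\beta .
\]
\end{theorem}
\begin{proof}
For $k=1,3$, the functions
\[
E_k(\xi):=\frac{m(k\xi_0+\xi)+m(k\xi_0-\xi)}2,\qquad O_k(\xi):=\frac{m(k\xi_0+\xi)-m(k\xi_0-\xi)}{2i}
\]
extend holomorphically to a neighbourhood of $0$. Moreover, $O_k(0)=0$, $E_1(0)=\lambda$ and $E_3(0)=3^\alpha\lambda\ne\lambda$. We use the same letters for the operators $E_k(D)$ and $O_k(D)$. Like $m(D)$, they map real functions to real functions.

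Put $\vartheta:=\xi_0\cdot x$. Let $f\in\mathcal S$ be real, with spectrum in a small ball about $0$. Taking real and imaginary parts in $m(D)(e^{ik\vartheta}f)=e^{ik\vartheta}(E_kf+iO_kf)$, we get
\begin{equation}\label{trig}
\begin{aligned}
m(D)(f\cos k\vartheta)&=\cos k\vartheta\,E_kf-\sin k\vartheta\,O_kf,\\
m(D)(f\sin k\vartheta)&=\sin k\vartheta\,E_kf+\cos k\vartheta\,O_kf .
\end{aligned}
\end{equation}
The function $a\sin\vartheta$ is not yet a solution, because the term $\cos\vartheta\,O_1a$ need not vanish on its nodal set. Since $E_3-E_1$ has no zeros near the origin, we can correct it by setting
\[
b:=\Big(\frac{O_1}{E_3-E_1}\Big)(D)\,a,\qquad u:=a\sin\vartheta+b\,(\cos\vartheta-\cos3\vartheta).
\]
Both functions are real and belong to $\mathcal S$, and $O_1a+E_1b=E_3b$. Hence \eqref{trig} gives
\[
m(D)u=\sin\vartheta\,(E_1a-O_1b)+(\cos\vartheta-\cos3\vartheta)\,E_3b+\sin3\vartheta\,O_3b .
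\]
Now $\cos\vartheta-\cos3\vartheta=2\sin2\vartheta\sin\vartheta$ and $\sin3\vartheta=(1+2\cos2\vartheta)\sin\vartheta$. Therefore
\[
u=A\sin\vartheta,\qquad (m(D)-\lambda)u=F\sin\vartheta,
\]
where
\begin{align*}
A&:=a+2b\sin2\vartheta,\\
F&:=(E_1-\lambda)a-O_1b+2\sin2\vartheta\,(E_3-\lambda)b+(1+2\cos2\vartheta)\,O_3b .
\end{align*}
Each term of $A-a$ and of $F$ is a trigonometric polynomial times $p(D)a$, where $p$ is holomorphic near $0$ and $p(0)=0$. For small $\sigma_0$, Lemma \ref{mult} shows that
\[
|\partial^\beta(A-a)|+|\partial^\beta F|\le C'_\beta\,\rho\,a\quad\text{for all }\beta .
\]
Since $\rho\le\sigma_0$, a further decrease of $\sigma_0$ ensures $a/2\le A\le2a$. In particular, $u\not\equiv0$ and $|u|\le2a$.

Let $V:=-F/A$. The functions $A$ and $F$ have compact spectrum, so they are entire and $V$ is real-analytic. By \eqref{aest}, every derivative of $A$ is $O(a)$. The bounds on $\partial^\beta V$ now follow by induction on $|\beta|$, on differentiating $AV=-F$.
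\end{proof}

\begin{corollary}\label{Landis}
Let $n\ge1$, $s\in(0,\infty)\setminus\N$, let $\omega:[0,\infty)\to[0,\infty)$ be non-decreasing, and put $g(x):=e^{\omega(|x|)}$.

Suppose that \eqref{BD} fails. If $u\in L^1_g(\R^n)$ satisfies $(-\Delta)^su+Vu=0$ outside some ball, where $V$ is a complex measurable function with $|V|\le Cg^{1/2}$, then $u=0$. In particular, this applies to every bounded $V$.

Conversely, suppose that \eqref{BD} holds. Then for all $\lambda,\eps>0$ there are a real $V$ with $|V|\le\eps$, tending to zero at infinity with all its derivatives, and a real $u\in\mathcal S\cap L^1_g$, $u\not\equiv0$, such that
\[
(-\Delta)^su+(V-\lambda)u=0\quad\text{on }\R^n,\qquad |u|\le1/g .
\]
\end{corollary}
\begin{proof}
In the first case, $T(r)\le C'e^{-\omega(r)/2}\|u\|_{L^1_g}$ for large $r$, and Theorem \ref{unique} applies. In the second, use Theorem \ref{exist} with $|\xi_0|^{2s}=\lambda$ and a sequence satisfying \eqref{adecay} and $\sigma\le\min\{\sigma_0,\eps/C_0\}$. Then multiply $u$ by a small constant.
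\end{proof}

\begin{remark}
By the Cauchy--Schwarz inequality, a solution with bounded potential vanishes as soon as
\[
\int_{\R^n}e^{c|x|/\log(e+|x|)}\,|u(x)|^2\,dx<\infty\quad\text{for some }c>0 .
\]
This strengthens both qualitative theorems of \cite{RW19} and removes their restrictions on $s$ and $\nabla V$. On the other hand, non-zero solutions of size $O(\exp(-|x|/\log^\gamma|x|))$ exist for every $\gamma>1$. The proof of Corollary \ref{Landis} also covers anisotropic operators such as $\sum_j(-\partial_j^2)^s$: take $\xi_0$ with no zero coordinates.
\end{remark}

We turn to rapidly decaying potentials. A function $\Psi:(0,\infty)\to[0,\infty)$ is a \emph{complete Bernstein function} if it extends holomorphically to $\C\setminus(-\infty,0]$ and $\Im\Psi(z)\ge0$ for $\Im z>0$, see \cite[Ch.~6]{SSV12}. Such a function grows at most linearly, and $\Psi'>0$ on $(0,\infty)$ unless $\Psi$ is constant. Examples are $z^s$, $0<s<1$, and the relativistic kinetic energy $\sqrt{z+M^2}-M$. If $\Psi$ is unbounded and $V\in C_c^\infty$ is real, the essential spectrum of $\Psi(-\Delta)+V$ is $[\Psi(0+),\infty)$.

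\begin{theorem}\label{embedded}
Let $n\ge1$, and let $\Psi$ be an unbounded complete Bernstein function which is not affine. For every $\lambda>\Psi(0+)$ there is a radial potential $V\in C_c^\infty(\R^n)$, $V\le0$, such that $\lambda$ is an eigenvalue of $\Psi(-\Delta)+V$ on $L^2(\R^n)$.
\end{theorem}
\begin{proof}
Write $\lambda=\Psi(k^2)$, $k>0$. We separate the zero of the symbol from its non-local part by means of
\[
Q(z):=\frac1{\Psi(z)-\lambda}-\frac1{\Psi'(k^2)(z-k^2)} .
\]
The function $-1/(\Psi-\lambda)$ maps the upper half-plane into itself. The measure in its Nevanlinna representation is carried by $(-\infty,0]\cup\{k^2\}$, and passing to $-Q$ removes exactly the atom at $k^2$. So $Q$ is holomorphic in $\C\setminus(-\infty,0]$, and $\Im Q(z)\le0$ for $\Im z>0$. On $(0,\infty)$ it is non-increasing and tends to $0$ at infinity, hence it is non-negative. These properties characterize Stieltjes functions vanishing at infinity \cite[Ch.~7]{SSV12}. Since $Q(0+)$ is finite, we obtain
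\[
Q(z)=\int_{(0,\infty)}\frac{\nu(dt)}{z+t},\qquad \nu\ge0,\qquad \int_{(0,\infty)}\frac{\nu(dt)}t<\infty .
\]
Here $\nu\ne0$, because $\Psi$ is not affine. It follows that $Q(|\xi|^2)=\widehat K(\xi)$, where
\[
K(x):=\int_{(0,\infty)}\int_0^\infty(4\pi r)^{-n/2}e^{-tr-|x|^2/(4r)}\,dr\,\nu(dt).
\]
This kernel is integrable, radially decreasing and strictly positive.

Let $J$ be the solution of $J''+\frac{n-1}rJ'+k^2J=0$ with $J(0)=1$, $J'(0)=0$, and let $r_0$ be its first positive zero. This zero is simple. Let $Y$ be a second real solution on $(0,\infty)$, normalized by $r^{n-1}(JY'-J'Y)=1$. For small $\eta\in(0,1)$, the function $J$ takes both signs on $(r_0-\eta,r_0+\eta)$. So there is a smooth $f\ge0$, compactly supported in this interval, with
\begin{equation}\label{f}
\int_0^\infty f(t)\,t^{n-1}\,dt=1,\qquad \int_0^\infty f(t)J(t)\,t^{n-1}\,dt=0 .
\end{equation}
Put
\[
v(r):=\int_r^\infty\big(J(t)Y(r)-J(r)Y(t)\big)f(t)\,t^{n-1}\,dt .
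\]
Then $v''+\frac{n-1}rv'+k^2v=-f$, and $v=0$ for $r\ge r_0+\eta$. By \eqref{f}, $v$ is a constant multiple of $J$ for $r\le r_0-\eta$. Thus, regarded as radial functions on $\R^n$,
\[
v\in C_c^\infty(\R^n),\qquad (-\Delta-k^2)v=f .
\]
Define
\[
u:=\frac v{\Psi'(k^2)}+K*f .
\]
This function is real and radial, and it lies in every Sobolev space $H^N(\R^n)$. By the definition of $Q$, it satisfies $(\Psi(-\Delta)-\lambda)u=f$.

Consider the shell $\Sigma:=\{r_0-\eta\le|x|\le r_0+\eta\}$. Since $J=O(\eta)$ on $[r_0-\eta,r_0+\eta]$, we have $|v|\le C\eta$ on $\Sigma$. On the other hand,
\[
K*f\ge\inf_{|y|\le2r_0+2}K(y)\int_{\R^n}f\,dx\ge c>0\quad\text{on }\Sigma .
\]
The constants $C$ and $c$ do not depend on $\eta$. Hence $u>0$ on $\Sigma$ if $\eta$ is small. Let $V:=-f/u$ on $\Sigma$ and $V:=0$ elsewhere. Then $V\in C_c^\infty(\R^n)$, $V\le0$, and $\Psi(-\Delta)u+Vu=\lambda u$.
\end{proof}

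The next theorem shows that, for the fractional Laplacian, such eigenfunctions cannot decay rapidly.

\begin{theorem}\label{Kato}
Let $0<s<1$, and let $V\in L^\infty(\R^n)$ be complex-valued. Assume that either
\[
\lambda>0\ \text{ and }\ V(x)=O(1/|x|),\qquad\text{or}\qquad\lambda<0\ \text{ and }\ V(x)\to0,
\]
as $|x|\to\infty$. If $(-\Delta)^su+Vu=\lambda u$ and $(1+|x|)^Nu\in L^2(\R^n)$ for every $N$, then $u=0$.

Conversely, let $\lambda>0$, and let $\kappa(r)\to\infty$ arbitrarily slowly. Then there is a smooth real $V$, with $|V(x)|\le\kappa(|x|)/|x|$ for large $|x|$, such that $(-\Delta)^su+Vu=\lambda u$ has a solution $u\in\mathcal S\setminus\{0\}$.
\end{theorem}
\begin{proof}
By scaling, we may assume that $\lambda=\pm1$. Let $f:=-Vu$. For $\varphi\in C_c^\infty(\R^n)$, the functions $u_\varphi:=\varphi*u$ and $f_\varphi:=\varphi*f$ belong to $\mathcal S$, and
\[
(|\xi|^{2s}-\lambda)\,\widehat{u_\varphi}=\widehat{f_\varphi}.
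\]
So both $\widehat{u_\varphi}$ and $|\xi|^{2s}\widehat{u_\varphi}$ are smooth. None of the functions $|t|^{2s}t^k$, $k=0,1,\dots$, is smooth at $t=0$. Hence $\widehat{u_\varphi}$ vanishes to infinite order at the origin along every line. Therefore $u_\varphi,f_\varphi\in\mathcal S_0$.

If $\lambda=-1$, then $u_\varphi=P(|D|)f_\varphi$ with $P(r)=(r^{2s}+1)^{-1}$. This function satisfies the hypothesis of Lemma \ref{sector} for any $d\in(\frac\pi2,\frac\pi{2s})$. If $\lambda=1$, take instead
\[
P(r):=\frac1{r^{2s}-1}-\frac1{s(r^2-1)} .
\]
The singularity of $P(e^y)$ at $y=0$ is removable, and all other singularities have $|\Im y|\ge\pi$. So Lemma \ref{sector} applies with $d=3\pi/4$. The function $v:=s\,(u_\varphi-P(|D|)f_\varphi)\in\mathcal S$ satisfies $(-\Delta-1)v=f_\varphi$, and we can estimate it by Lemma \ref{Carl}.

Letting $\varphi$ run through an approximate identity, we obtain, for all admissible $N$,
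\[
\|u\|_N\le C\|Vu\|_N+\frac1{2s\sqrt N}\,\|Vu\|_{N+1}.
\]
Here $C$ does not depend on $N$, and the last term is absent if $\lambda=-1$. If $\lambda=1$, then $|x|V$ is bounded, so this term is at most $\frac14\|u\|_N$ for large $N$. Choose $R\ge1$ such that $C|V|\le\frac14$ on $\{|x|>R\}$. Then
\[
\|u\|_N\le\tfrac12\|u\|_N+C\|V\|_{L^\infty}R^N\|u\|_{L^2}
\]
for all large admissible $N$. Thus $\|u\|_N=O(R^N)$, which forces $u=0$ on $\{|x|>R\}$. By the equation, $(-\Delta)^su$ vanishes there as well. Theorem \ref{unique} now gives $u=0$.

The converse follows from Theorem \ref{exist} and \eqref{sparse}.
\end{proof}

\section{Concluding remarks}\label{S5}

The usual proof of Kato's theorem has two steps. One first shows that an eigenfunction of positive energy decays faster than every power, and then that such a function vanishes. Theorem \ref{Kato} says that the second step survives for $0<s<1$. Theorem \ref{embedded} shows that the first one does not. In its proof, $u$ coincides outside a ball with the positive function $K*f$. For $\Psi(z)=z$ this tail is absent, since $\nu=0$, and the construction breaks down.

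\begin{remark}
Among the operators $\Psi(-\Delta)$ with an unbounded complete Bernstein function $\Psi$, Kato's theorem therefore holds exactly for the local ones. For differential operators of higher order, embedded eigenvalues with $V\in C_c^\infty$ were already known, see \cite{FSWY20}. For $\lambda<0$, polynomial upper bounds for eigenfunctions and matching lower bounds for ground states go back to \cite{CMS90}. Theorem \ref{Kato} rules out rapid decay for every bound state of negative energy, whatever its sign changes.
\end{remark}

Corollary \ref{Landis} concerns decay in all directions at once. We have not addressed the quantitative form of the problem, that is, the optimal lower bound for a solution on a single distant unit ball, for which see \cite{RW19}. Nor do the arguments cover the variable coefficients of \cite{K22}, since they rely on translation invariance.

\end{document}
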